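# A Higher-Order Delaunay Proof of the Fejes Tóth Conjecture on Angles Between Lines in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1959, Fejes Tóth conjectured that the sum of the pairwise angles between $N$ lines through the origin of $\mathbb R^3$ is largest when the lines are divided as evenly as possible among three perpendicular axes. The problem is difficult because the angle between lines is not a metric of negative type and the conjectured maximizers form continuous families. Published results cover only $N\le 7$. We prove the conjecture for every $N$: the maximal angle sum is $\frac{\pi}{2}\lfloor N^2/3\rfloor$. The proof uses the spherical triangles whose circumscribed caps contain a prescribed number of the lines, and an exact identity that links their number and total area to the conjectured value. We then construct explicit weights that transfer the contribution of each triangle to its sides without overcharging any pair of lines. The argument is elementary and requires no computer assistance. As applications, we obtain sharp bounds for random lines and for all powers of the angle with exponent at least one.

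## 1 Introduction

How widely a collection of lines can be spread is a basic question in discrete geometry, frame theory, and the statistics of axial data. Let $x_1,\dots,x_N\in\mathbb R^3$ be unit vectors spanning $N$ lines, not necessarily distinct. The angle between the $i$-th and $j$-th lines is $\theta_{ij}=\arccos|\langle x_i,x_j\rangle|\in[0,\pi/2]$, and a natural measure of dispersion is
$$S=\sum_{1\le i<j\le N}\theta_{ij}.$$
If the lines are divided as evenly as possible among three perpendicular axes, then $\lfloor N^2/3\rfloor$ pairs are perpendicular and all other pairs coincide. Fejes Tóth (1959) conjectured that no configuration has a larger angle sum.

The corresponding problem in the plane is well understood. There the angle is a metric of negative type, so it is a squared Hilbert distance, and the angle sum is a constant minus a squared discrepancy (Bilyk and Matzke, 2019). This representation is unavailable in three dimensions. Moreover, the conjectured optimum is highly degenerate. Any perpendicular pair in the plane of two of the axes can be rotated within that plane without changing $S$, and a proof must be exact on all of the resulting configurations.

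Earlier work has treated small $N$, non-sharp bounds, and modified objectives. Fejes Tóth (1959) settled $N\le 6$ and gave an asymptotic bound, which was improved by Fodor, Vígh and Zarnócz (2016) and by Bilyk and Matzke (2019). Lim and McCann (2021, 2022) replaced the angle by its $\alpha$-th power and verified the analogous statement for sufficiently large $\alpha$. Most recently, Ben-Av, Chen, Goldberger and Okoudjou (2026) settled $N=7$ by classifying the possible orthogonality graphs of a maximizer. Table 1 compares these results with ours.

**Table 1.** Results on the angle sum of $N$ lines in $\mathbb R^3$.

| Reference | Exact maximum | Asymptotic bound on $2S/N^2$ |
|---|---|---|
| Fejes Tóth (1959) | $N\le6$ | $2\pi/5\approx1.257$ |
| Fodor, Vígh and Zarnócz (2016) | – | $3\pi/8\approx1.178$ |
| Bilyk and Matzke (2019) | – | $\pi/2-23/50\approx1.111$ |
| Ben-Av et al. (2026) | $N\le7$ | – |
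| This paper | all $N$ | $\pi/3\approx1.047$ (sharp) |

We approach the problem through higher-order Delaunay triangles on the sphere. Our contributions are as follows.

- **A proof of the conjecture for every number of lines.** Theorem 1 shows that $S\le\frac\pi2\lfloor N^2/3\rfloor$ for all $N$. This includes the values of $N$ not divisible by three, for which even a sharp bound over probability measures is too weak.

- **A reduction to a single triangle and a single edge.** We show that the conjecture follows once a function of two real variables satisfies two conditions, neither of which involves $N$. The reduction combines two classical tools: subset counting (Clarkson and Shor, 1989) and an alternation argument of the kind used for halving lines (Lovász, 1971).

- **Closed-form weights that lose nothing.** We construct such a function by correcting an exact additive decomposition of spherical area. The correction makes perpendicular pairs free of charge, which is necessary for a sharp bound.

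Section 2 sets up the counting identity and the reduction. Section 3 constructs the weights, and Section 4 establishes their properties and the main theorem. Section 5 works through three examples, Section 6 gives applications, and Section 7 concludes. Complete proofs appear in the Supplementary Material at the end of the paper.

## 2 Geometric Framework and Reduction

This section reduces the conjecture to a local problem. Section 2.1 expresses the conjectured value as a sum over triangles. Section 2.2 bounds the total weight that these triangles can place on one edge.

### 2.1 Triangles of Prescribed Depth

Let $N\ge3$ and $\mathcal X=\{\pm x_1,\dots,\pm x_N\}\subset\mathbb S^2$. Maximizing $S$ is equivalent to minimizing the *deficit*
$$D=\sum_{i<j}\Big(\frac\pi2-\theta_{ij}\Big)=\frac\pi2\binom N2-S .$$

**Assumption 1 (General position).** Any three of $x_1,\dots,x_N$ are linearly independent, and no four points of $\mathcal X$ from four different lines lie in a common affine plane.

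Each requirement excludes the zero set of a nonzero real-analytic function on $(\mathbb S^2)^N$. The assumption therefore holds on a dense set. Since $D$ is continuous, it costs no generality in proving a lower bound on $D$.

Any three linearly independent unit vectors span a spherical triangle $T$, whose area we denote by $|T|$. The plane through the vertices misses the origin, so it cuts off an open cap of angular radius $\rho\in(0,\pi/2)$. We call this the *circumcap* of $T$, and we call its center and radius the *circumcenter* and *circumradius*.

**Definition 1.** Let $T$ be a triangle whose vertices are points of $\mathcal X$ from three different lines. The *depth* of $T$ is the number of points of $\mathcal X$ in its circumcap. The set of such triangles with depth $j$ is denoted by $\mathcal T_j$.

A closed cap of radius less than $\pi/2$ contains no antipodal pair. Hence the depth counts how many of the other $N-3$ lines meet the circumcap. The triangles of depth zero form the spherical Delaunay triangulation of $\mathcal X$.

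**Proposition 1.** *Under Assumption 1, for every integer $1\le k\le N-2$,*
$$\sum_{T\in\mathcal T_{k-1}}\Big(\frac\pi2-|T|\Big)=2\pi\Big\{kN-3\binom{k+1}2\Big\}.\tag{1}$$

For $k=\lfloor N/3\rfloor$, the expression in braces is the number of coincident pairs in the conjectured maximizer. It therefore suffices to bound the left side of (1) by $4D$.

**Remark 1.** Identities of this type are known in the theory of higher-order Voronoi diagrams. Counts of triangles by depth go back to Lee (1982) and Clarkson and Shor (1989), and Edelsbrunner, Garber and Saghafian (2025) showed that simplices of a fixed depth cover space with constant multiplicity. We include a direct proof of the antipodal version needed here.

### 2.2 Pencils of Caps and Edge Weights

An *edge* is a pair $e=\{x,y\}$ of linearly independent unit vectors, and its *length* is $\ell=\arccos\langle x,y\rangle\in(0,\pi)$. Let $m=(x+y)/\|x+y\|$, and let $\nu$ be a unit vector perpendicular to $x$ and $y$. The open caps of radius less than $\pi/2$ with $x$ and $y$ on their boundary form the *pencil*
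$$C(s)=\{z\in\mathbb S^2:\langle z,\,m\cos s+\nu\sin s\rangle>\cos(\ell/2)\cos s\},\qquad |s|<\pi/2.\tag{2}$$

If $T=\{x,y,z\}$ is a triangle, its circumcap is $C(s_z)$ for a unique $s_z$. We define the *offset* of $T$ at $e$ by $s(T,e)=s_z\,\mathrm{sign}\langle z,\nu\rangle$. This is the signed distance from the great circle through $e$ to the circumcenter, counted positively on the side of $z$.

One edge may belong to many triangles of the same depth. The next lemma shows that their total weight is nevertheless bounded when the weight is odd in the offset.

**Lemma 1.** *Suppose that Assumption 1 holds and $1\le k\le N-2$. Let $u:(-\pi/2,\pi/2)\to\mathbb R$ be odd, nondecreasing on $[0,s_0]$, and nonincreasing on $[s_0,\pi/2)$, where $0\le s_0<\pi/2$. Then every edge $e\subset\mathcal X$ satisfies*
$$\sum_{T\in\mathcal T_{k-1}:\,T\supset e}u\big(s(T,e)\big)\le2u(s_0).$$

In view of Proposition 1 and Lemma 1, we seek a weight $U(\ell,s)$, odd in $s$, with the following two properties.

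**(A)** Every spherical triangle $T$, with side lengths $\ell_i$ and offsets $s_i$, satisfies $\sum_{i=1}^3U(\ell_i,s_i)\ge\pi/2-|T|$.

**(B)** For each $\ell\in(0,\pi)$ there is $s_0\in[0,\pi/2)$ such that $U(\ell,\cdot)$ is nondecreasing on $[0,s_0]$ and nonincreasing on $[s_0,\pi/2)$, with $U(\ell,s_0)=(\pi/2-\ell)_+$.

## 3 Construction of the Weights

This section constructs $U$ in two steps. We first give a weight that satisfies (A) with equality, and then add a correction that enforces (B).

### 3.1 An Additive Decomposition of Area

For $\ell\in(0,\pi)$ and $|s|<\pi/2$, define $\rho\in(0,\pi/2)$, $\lambda\in(0,\pi)$ and $\beta\in(-\pi/2,\pi/2)$ by
$$\cos\rho=\cos\frac\ell2\,\cos s,\qquad \cot\lambda=\cot\frac\ell2\,\sin s,\qquad \tan\beta=\frac{\tan s}{\sin(\ell/2)}.\tag{3}$$
For $s>0$, consider the isosceles triangle formed by the edge and the center of $C(s)$. By Napier's rules, it has legs $\rho$, apex angle $2\lambda$ and base angles $\beta$. We call $\lambda$ the *half-angle* of the edge. The relations (3) are equivalent to
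$$\sin\frac\ell2=\sin\rho\,\sin\lambda,\qquad \tan s=\tan\rho\,\cos\lambda,\qquad \tan\beta=\frac{\cot\lambda}{\cos\rho}.\tag{4}$$
Thus $(\ell,s)$ and $(\rho,\lambda)$ are two coordinate systems on the same set. The reflection $s\mapsto-s$ fixes $\rho$ and sends $(\lambda,\beta)$ to $(\pi-\lambda,-\beta)$. Consequently,
$$U_0=3\Big(\frac\pi2-\lambda\Big)-2\beta$$
is odd in $s$.

**Proposition 2.** *The half-angles of the sides of any spherical triangle $T$ satisfy $\lambda_1+\lambda_2+\lambda_3=\pi$, and*
$$\sum_{i=1}^3U_0(\ell_i,s_i)=\frac\pi2-|T|.$$
*Conversely, any $\rho\in(0,\pi/2)$ and any positive $\lambda_1,\lambda_2,\lambda_3$ with sum $\pi$ are the circumradius and half-angles of a spherical triangle.*

To compare $U_0$ with the target value $\pi/2-\ell$, put
$$V(\rho,\lambda)=\frac\pi2-\ell-U_0=3\lambda+2\beta-\pi-\ell\quad(0<\lambda\le\pi/2),\qquad \gamma(\rho)=3-\frac2{\cos\rho}.$$
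The function $V$ extends continuously by $V(\rho,0)=0$, and $\gamma$ is decreasing.

**Lemma 2.** *For fixed $\rho$ and $0<\lambda<\pi/2$,*
$$-\partial_\lambda U_0=3-\frac{2\cos^2s}{\cos\rho}\ge\gamma(\rho),\qquad \partial_\lambda V=\gamma(\rho)+\frac{2\sin s\,(\sin s-\cos\rho)}{\cos\rho}.\tag{5}$$
*For fixed $\ell$ and any differentiable function $v(\rho,\lambda)$,*
$$\frac{d}{ds}(U_0+v)=\{\gamma(\rho)-\partial_\lambda v\}\cot\rho\,\sin\lambda+\partial_\rho v\,\cos\lambda.\tag{6}$$

Since $\gamma(\pi/4)>0$, formula (6) with $v=0$ shows that $U_0(\pi/2,s)>0$ for small $s>0$. Hence $U_0$ charges perpendicular pairs and violates (B).

### 3.2 A Closed-Form Correction

Let $\rho_*=\arccos(1/\sqrt3)$, the circumradius of an octant. For $\pi/4<\rho<\rho_*$, define
$$\lambda_+=\arcsin\frac1{\sqrt2\,\sin\rho},\qquad \lambda_-=\pi-2\lambda_+,\qquad \kappa(\rho)=\frac{-V(\rho,\lambda_+)}{\pi/2-\lambda_+}.$$
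These are smooth functions of $\rho$, and $0<\lambda_-<\pi/3<\lambda_+<\pi/2$. By (4), an edge with half-angle $\lambda_+$ has length $\pi/2$. The triangle with half-angles $(\lambda_+,\lambda_+,\lambda_-)$ therefore has one vertex perpendicular to the other two. Such triangles occur in the conjectured maximizers, so the correction must preserve equality in (A) for them.

**Lemma 3.** *We have $\partial_\lambda V(\pi/4,\lambda)\le\gamma(\pi/4)$ for $0<\lambda<\pi/2$. Moreover, for $\pi/4<\rho<\rho_*$:*

1. *$V(\rho,\lambda_-)=-2V(\rho,\lambda_+)=\kappa(\rho)\lambda_-$;*
2. *$\partial_\lambda V(\rho,\lambda)\le\gamma(\rho)\le\kappa(\rho)$ for $\lambda_-\le\lambda\le\lambda_+$;*
3. *$\kappa'(\rho)\,(\pi/2-\lambda_+)\cos\lambda_+=-\{\kappa(\rho)-\gamma(\rho)\}\cot\rho\,\sin\lambda_+$, and in particular $\kappa'(\rho)\le0$.*

**Definition 2.** For $0\le\lambda\le\pi/2$, let
$$v(\rho,\lambda)=\begin{cases}
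V(\pi/4,\lambda), & \rho\le\pi/4,\\
\kappa(\rho)\,\lambda, & \pi/4<\rho<\rho_*,\quad 0\le\lambda\le\lambda_-,\\
V(\rho,\lambda), & \pi/4<\rho<\rho_*,\quad \lambda_-\le\lambda\le\lambda_+,\\
\kappa(\rho)\,(\lambda-\pi/2), & \pi/4<\rho<\rho_*,\quad \lambda_+\le\lambda\le\pi/2,\\
0, & \rho\ge\rho_*.
\end{cases}\tag{7}$$
Extend $v$ to $0\le\lambda\le\pi$ by $v(\rho,\pi-\lambda)=-v(\rho,\lambda)$, and set $U=U_0+v$.

**Lemma 4.** *The function $v$ is well defined and continuous, with $v(\rho,0)=v(\rho,\pi/2)=0$. Hence $U$ is continuous and odd in $s$.*

## 4 Sharp Bounds

### 4.1 The Bound for a Triangle

Property (A) rests on two inequalities between the area and the sides of a spherical triangle.

**Lemma 5.** *Let $T$ be a spherical triangle with side lengths $a,b,c$ and circumradius $\rho$.*

1. *If $a,b,c\le\pi/2$, then $|T|\ge a+b+c-\pi$.*
2. *If $\rho\ge\pi/4$ and the side of length $c$ has half-angle at least $\pi/2$, then $|T|\ge a+b-c$.*

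Lemma 5 gives (A) directly for triangles with $\rho\ge\pi/4$ whose three weights all come from the third line of (7) or its reflection. The linear pieces of (7) have the largest slope of $v(\rho,\cdot)$, and this allows the other triangles to be reduced to that case. The reduction is in the spirit of the subadditivity arguments of Gomory and Johnson (1972).

**Proposition 3.** *The weight $U$ of Definition 2 satisfies (A).*

### 4.2 The Bound for an Edge

Along the pencil of an edge shorter than $\pi/2$, the weight rises from zero until the cap has radius $\pi/4$. At that radius it equals $\pi/2-\ell$, and it never rises again. For all other edges it never rises at all.

**Proposition 4.** *The weight $U$ of Definition 2 satisfies (B).*

### 4.3 The Angle Sum

Combining the counting identity with (A) and (B) gives our main result, which requires no general position assumption.

**Theorem 1.** *For every $N\ge1$, any $N$ lines through the origin of $\mathbb R^3$ satisfy*
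$$\sum_{i<j}\theta_{ij}\le\frac\pi2\Big\lfloor\frac{N^2}3\Big\rfloor .$$
*Equality holds when the lines are divided as evenly as possible among three perpendicular axes.*

**Remark 2.** The rounding in Theorem 1 comes from the integrality of the depth. The proof gives $D\ge\frac\pi2\{kN-3\binom{k+1}2\}$ for each integer $1\le k\le N-2$, and the choice $k=\lfloor N/3\rfloor$ is exact in all three residue classes of $N$.

## 5 Worked Examples

We illustrate the weights for $k=1$, where the triangles are the radial projections of the facets of the convex hull of $\mathcal X$. The last two configurations are limits of configurations satisfying Assumption 1.

**Example 1: Three perpendicular axes.** The hull is an octahedron. Each triangle has $\rho=\rho_*$, $\lambda_i=\pi/3$ and $\beta_i=\pi/4$. All weights vanish, in agreement with $|T|=\pi/2$ and $D=0$.

**Example 2: A maximizer with no perpendicular triple.** Take three coplanar lines at mutual angle $\pi/3$, together with their common perpendicular. The hull is a hexagonal bipyramid, whose twelve triangles have sides $(\pi/2,\pi/2,\pi/3)$ and area $\pi/3$. The weights are $(0,0,\pi/6)$, so (A) is an equality. Each short edge lies in two triangles and receives its full allowance $2(\pi/2-\pi/3)$ from Lemma 1. Accordingly, $S=5\pi/2$, the maximum for $N=4$.

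**Example 3: The diagonals of a cube.** Split each face into two triangles of area $\pi/3$. Here $\rho=\rho_*$, the cube edges have weight $\pi/12$, and the face diagonals have weight zero. Property (A) is again an equality. However, each cube edge receives only $\pi/6\approx0.524$ of its allowance $2\arcsin(1/3)\approx0.680$, and the configuration is not optimal.

## 6 Applications

**Application to Random Lines.** Bilyk and Matzke (2019) formulated a version of the conjecture for probability measures. Its three-dimensional case follows from Theorem 1.

**Corollary 1.** *The angle $\Theta$ between two independent, identically distributed random lines through the origin of $\mathbb R^3$ satisfies $\mathbb E[\Theta]\le\pi/3$. The uniform distribution on three perpendicular axes attains this value.*

**Application to Powers of the Angle and Frame Potentials.** Theorem 1 also settles, in three dimensions, the family of problems studied by Lim and McCann (2021, 2022) for all $\alpha\ge1$. In addition, it extends to every $N$ the frame potential bound that Ben-Av et al. (2026) deduced in the same way for $N\le7$.

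**Corollary 2.** *For $\alpha>1$, $0<p\le1$, and any unit vectors $x_1,\dots,x_N\in\mathbb R^3$,*
$$\sum_{i<j}\Big(\frac{2\theta_{ij}}\pi\Big)^\alpha\le\Big\lfloor\frac{N^2}3\Big\rfloor,\qquad \sum_{i<j}|\langle x_i,x_j\rangle|^p\ge\binom N2-\Big\lfloor\frac{N^2}3\Big\rfloor .$$
*In either inequality, equality holds if and only if the lines are divided as evenly as possible among three perpendicular axes.*

Example 2 shows that this uniqueness does not extend to $\alpha=1$.

## 7 Conclusion

We have proved the conjecture of Fejes Tóth in its original three-dimensional form, for every number of lines. The proof combines an exact count of triangles of a fixed depth with explicit weights on their sides. Two questions are not resolved here. We do not classify all cases of equality in Theorem 1. We also do not prove the later extension of the conjecture to $\mathbb R^d$ with $d\ge4$, since Propositions 1 and 2 depend on Euler's and Girard's formulas on the two-dimensional sphere.

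## References

Ben-Av, R., Chen, X., Goldberger, A. and Okoudjou, K. (2026), 'Fejes Tóth's angle-sum conjecture for at most seven lines in $\mathbb R^3$, with an application to $p$-frame potentials', arXiv:2612.31643.

Bilyk, D. and Matzke, R. W. (2019), 'On the Fejes Tóth problem about the sum of angles between lines', *Proceedings of the American Mathematical Society* **147**, 51–59.

Clarkson, K. L. and Shor, P. W. (1989), 'Applications of random sampling in computational geometry, II', *Discrete & Computational Geometry* **4**, 387–421.

Edelsbrunner, H., Garber, A. and Saghafian, M. (2025), 'On spheres with $k$ points inside', in *41st International Symposium on Computational Geometry*.

Fejes Tóth, L. (1959), 'Über eine Punktverteilung auf der Kugel', *Acta Mathematica Academiae Scientiarum Hungaricae* **10**, 13–19.

Fodor, F., Vígh, V. and Zarnócz, T. (2016), 'On the angle sum of lines', *Archiv der Mathematik* **106**, 91–100.

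Gomory, R. E. and Johnson, E. L. (1972), 'Some continuous functions related to corner polyhedra', *Mathematical Programming* **3**, 23–85.

Lee, D. T. (1982), 'On $k$-nearest neighbor Voronoi diagrams in the plane', *IEEE Transactions on Computers* **C-31**, 478–487.

Lim, T. and McCann, R. J. (2021), 'On Fejes Tóth's conjectured maximizer for the sum of angles between lines', *Applied Mathematics & Optimization* **84**, 3217–3227.

Lim, T. and McCann, R. J. (2022), 'Maximizing expected powers of the angle between pairs of points in projective space', *Probability Theory and Related Fields* **184**, 1197–1214.

Lovász, L. (1971), 'On the number of halving lines', *Annales Universitatis Scientiarum Budapestinensis, Sectio Mathematica* **14**, 107–108.

Todhunter, I. (1886), *Spherical Trigonometry*, 5th edn, Macmillan, London.

---

# Supplementary Material

## S1 Proofs for Section 2

**Proof of Proposition 1.** For $0\le j\le N-3$, let $W_j=\sum_{T\in\mathcal T_j}(\pi/2-|T|)$. Fix $3\le r\le N$, choose $r$ of the lines, and let $P$ be the convex hull of their $2r$ unit vectors. All these vectors are vertices of $P$, and the origin is interior to $P$. A facet plane therefore contains no antipodal pair, so by Assumption 1 every facet is a triangle. Euler's formula gives $4r-4$ facets, and their radial projections tile the sphere. Thus
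$$\sum_{T\text{ facet of }P}\Big(\frac\pi2-|T|\Big)=\frac\pi2(4r-4)-4\pi=2\pi(r-3).$$

A triangle of depth $j$ is a facet of $P$ exactly when its three lines are chosen and none of the $j$ lines meeting its circumcap is chosen. Summing over all choices of $r$ lines gives
$$\sum_{j=0}^{N-r}\binom{N-3-j}{r-3}W_j=2\pi(r-3)\binom Nr,\qquad 3\le r\le N.\tag{S1}$$
The coefficient of $W_{N-r}$ is one, so this triangular system determines all the $W_j$.

Vandermonde's identity gives
$$\sum_{j=0}^{N-r}(j+1)\binom{N-3-j}{r-3}=\binom{N-1}{r-1},\qquad \sum_{j=0}^{N-r}\binom{j+2}2\binom{N-3-j}{r-3}=\binom Nr .$$
Since $N\binom{N-1}{r-1}=r\binom Nr$, the numbers $W_j=2\pi\{(j+1)N-3\binom{j+2}2\}$ solve (S1). Taking $j=k-1$ proves (1). ∎

**Proof of Lemma 1.** Let $e=\{x,y\}$ and $M(s)=\#(\mathcal X\cap C(s))$. By (2),
$$z\in C(s)\iff\langle z,\nu\rangle\tan s>\cos(\ell/2)-\langle z,m\rangle .$$
The points $\pm x,\pm y$ never lie in $C(s)$. Every other $z\in\mathcal X$ has $\langle z,\nu\rangle\ne0$. If $\langle z,\nu\rangle>0$, then $z\in C(s)$ exactly for $s>s_z$. If $\langle z,\nu\rangle<0$, then $z\in C(s)$ exactly for $s<s_z$.

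The values $s_z$ are distinct, by Assumption 1 and because the boundary of $C(s)$ contains no antipodal pair. Hence $M$ is a step function with jumps $\pm1$, and $M=N-2\ge k$ near both ends of $(-\pi/2,\pi/2)$.

The depth of $\{x,y,z\}$ is the smaller of the two one-sided limits of $M$ at $s_z$. The triangles of depth $k-1$ containing $e$ therefore correspond to the jumps between the values $k$ and $k-1$. These jumps alternate. They occur at points $a_1<b_1<\dots<a_q<b_q$, downward at each $a_i$ and upward at each $b_i$, where possibly $q=0$. The corresponding offsets are $-a_i$ and $b_i$. Since $u$ is odd, the sum in the lemma equals $\sum_i\{u(b_i)-u(a_i)\}$.

Let $\bar u(s)=u(\max\{-s_0,\min\{s,s_0\}\})$. Then $\bar u$ is nondecreasing and $u-\bar u$ is nonincreasing. Therefore
$$\sum_i\{u(b_i)-u(a_i)\}\le\sum_i\{\bar u(b_i)-\bar u(a_i)\}\le u(s_0)-u(-s_0)=2u(s_0).\qquad∎$$

## S2 Proofs for Section 3

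**Proof of Proposition 2.** Consider the arc of the circumcircle that joins the endpoints of side $i$ and avoids the third vertex. It is the minor arc if $s_i>0$, a semicircle if $s_i=0$, and the major arc if $s_i<0$. In each case it subtends the angle $2\lambda_i$ at the circumcenter. The three arcs partition the circle, so $\sum_i\lambda_i=\pi$. Conversely, three distinct points on a circle of radius $\rho<\pi/2$ are linearly independent, and they can be placed to cut off any prescribed arcs.

At either endpoint of side $i$, the geodesic to the circumcenter makes the signed angle $\beta_i$ with that side, counted positively toward the interior of $T$. The interior angle between sides $i$ and $j$ is therefore $\beta_i+\beta_j$. Girard's formula gives $|T|=2\sum_i\beta_i-\pi$, and hence
$$\sum_iU_0(\ell_i,s_i)=\frac{9\pi}2-3\pi-(|T|+\pi)=\frac\pi2-|T|.\qquad∎$$

**Proof of Lemma 2.** From (3) and (4), $\sin\rho\cos\lambda=\cos(\ell/2)\sin s$. Differentiating (4) with $\rho$ fixed gives
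$$\partial_\lambda\ell=\frac{2\sin\rho\cos\lambda}{\cos(\ell/2)}=2\sin s,\qquad \partial_\lambda\beta=-\frac{\cos\rho}{1-\sin^2\rho\sin^2\lambda}=-\frac{\cos^2s}{\cos\rho}.$$
These formulas imply (5). Differentiating (3) with $\ell$ fixed gives
$$\frac{d\rho}{ds}=\cos\lambda,\qquad \frac{d\lambda}{ds}=-\cot\rho\,\sin\lambda,\qquad \frac{d\beta}{ds}=\frac{\sin\lambda}{\sin\rho}.$$
Thus $dU_0/ds=(3\cos\rho-2)\sin\lambda/\sin\rho=\gamma(\rho)\cot\rho\sin\lambda$, and the chain rule yields (6). ∎

**Proof of Lemma 3.** If $\rho=\pi/4$ and $0<\lambda<\pi/2$, then $\tan s=\cos\lambda\in(0,1)$. Hence $0<\sin s<\cos\rho$, and the first assertion follows from (5). Now let $\pi/4<\rho<\rho_*$, and let $T$ have circumradius $\rho$ and half-angles $(\lambda_+,\lambda_+,\lambda_-)$.

(1) Two sides of $T$ have length $\pi/2$, so their common vertex is a pole of the third side. Therefore $|T|=\ell_3$, and $\sum_i(\pi/2-\ell_i)=\pi/2-|T|$. Subtracting the identity of Proposition 2 gives $2V(\rho,\lambda_+)+V(\rho,\lambda_-)=0$. By the definition of $\kappa$, we have $-2V(\rho,\lambda_+)=\kappa(\pi-2\lambda_+)=\kappa\lambda_-$.

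(2) In the pencil (2) of the third side, take $\nu$ to be the opposite vertex. This vertex lies on the boundary of the circumcap, so the offset of that side satisfies $\sin s=\cos\rho$. By (4), $s$ is strictly decreasing in $\lambda$ for fixed $\rho$. Consequently, for $0<\lambda\le\pi/2$,
$$\lambda\ge\lambda_-\iff s+\rho\le\pi/2.\tag{S2}$$
On $[\lambda_-,\lambda_+]$ we therefore have $0\le\sin s\le\cos\rho$, and (5) gives $\partial_\lambda V\le\gamma$.

Next, $U_0=-V$ at $\lambda=\lambda_+$ and $U_0=0$ at $\lambda=\pi/2$. Hence $\kappa$ is the average of $-\partial_\lambda U_0$ over $[\lambda_+,\pi/2]$, and $\kappa\ge\gamma$ by (5).

(3) Along the pencil with $\ell=\pi/2$ and $s>0$, we have $\lambda=\lambda_+(\rho)$ throughout $\pi/4<\rho<\rho_*$. The smooth function $U_0+\kappa(\rho)(\lambda-\pi/2)$ vanishes identically there. Applying (6) to it gives
$$0=(\gamma-\kappa)\cot\rho\,\sin\lambda_+-\kappa'\,(\pi/2-\lambda_+)\cos\lambda_+ ,$$
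which is the stated identity. The sign of $\kappa'$ follows from part (2). ∎

**Proof of Lemma 4.** For $\pi/4<\rho<\rho_*$, the pieces of (7) agree at $\lambda_-$ by Lemma 3(1), and at $\lambda_+$ by the definition of $\kappa$. Since $V(\pi/4,0)=V(\pi/4,\pi/2)=0$, we have $v(\rho,0)=v(\rho,\pi/2)=0$ for every $\rho$. The odd extension is therefore consistent.

It remains to check continuity at $\rho=\pi/4$ and $\rho=\rho_*$. The function $V$ is uniformly continuous on $[\pi/4,\rho_*]\times[0,\pi/2]$, and $|v|\le2|V(\rho,\lambda_+)|$ on both linear pieces.

As $\rho\downarrow\pi/4$, we have $\lambda_-\to0$, $\lambda_+\to\pi/2$ and $V(\rho,\lambda_+)\to0$. Hence $v(\rho,\cdot)\to V(\pi/4,\cdot)$ uniformly on $[0,\pi/2]$.

As $\rho\uparrow\rho_*$, both $\lambda_-$ and $\lambda_+$ tend to $\pi/3$, and Lemma 3(1) gives $V(\rho_*,\pi/3)=0$ in the limit. Hence $v(\rho,\cdot)\to0$ uniformly. ∎

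## S3 Proofs for Section 4

**Proof of Lemma 5.** Put $\sigma=(a+b+c)/2<\pi$ and $(\xi,\eta,\zeta)=(\sigma-a,\sigma-b,\sigma-c)$. These three numbers are positive and sum to $\sigma$. Write $X=\tan(\xi/2)$, $Y=\tan(\eta/2)$ and $Z=\tan(\zeta/2)$. We use L'Huilier's formula and the circumradius formula (Todhunter, 1886):
$$\tan^2\frac{|T|}4=XYZ\tan\frac\sigma2,\qquad \tan\rho=\frac{2\sin\frac a2\sin\frac b2\sin\frac c2}{\sqrt{\sin\sigma\sin\xi\sin\eta\sin\zeta}}.\tag{S3}$$

(1) Let $w=\sigma-\pi/2$. We may assume $w>0$, since otherwise the claim is trivial. Because $a,b,c\le\pi/2$, each of $\xi,\eta,\zeta$ is at least $w$, and their sum is $\pi/2+w$. Thus $(\xi,\eta,\zeta)$ is a convex combination of the permutations of $(w,w,\pi/2-w)$.

The function $t\mapsto\log\tan(t/2)$ has derivative $1/\sin t$, so it is concave on $(0,\pi/2)$. Therefore
$$\tan^2\frac{|T|}4\ge\tan^2\frac w2\,\tan\Big(\frac\pi4-\frac w2\Big)\tan\Big(\frac\pi4+\frac w2\Big)=\tan^2\frac w2 .$$
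It follows that $|T|\ge2w=a+b+c-\pi$.

(2) Let $A=X+Y+Z-XYZ$, $B=1-XY-YZ-ZX$, and $Q=\cos\frac\xi2\cos\frac\eta2\cos\frac\zeta2$. Then $\sin(\sigma/2)=AQ$ and $\cos(\sigma/2)=BQ$, so $A,B>0$. Also $\sin(a/2)=(Y+Z)\cos\frac\eta2\cos\frac\zeta2$, and similarly for $b$ and $c$. With this notation, (S3) becomes
$$\tan^2\frac{|T|}4=\frac{AXYZ}B,\qquad \tan\rho=\frac{(X+Y)(Y+Z)(Z+X)}{2\sqrt{ABXYZ}}.\tag{S4}$$

By the inscribed angle theorem, the half-angles of $T$ are the angles of the Euclidean triangle with the same vertices. The hypothesis on $c$ therefore gives $\sin^2\frac c2\ge\sin^2\frac a2+\sin^2\frac b2$. In particular $c\ge a$, so $Z\le X$. Multiplying by $(1+X^2)(1+Y^2)(1+Z^2)$ yields
$$(X+Y)^2(1+Z^2)\ge(Y+Z)^2(1+X^2)+(X+Z)^2(1+Y^2),$$
which simplifies to
$$XY-Z(X+Y+Z)\ge XY\{XY+Z(X+Y-Z)\}.$$
The right side is nonnegative, and so $(Y+Z)(Z+X)=XY+Z(X+Y+Z)\le2XY$.

Furthermore, $B>0$ implies $XY<1$, and hence $X+Y\le A$. Substituting both bounds into (S4) gives
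$$1\le\tan\rho\le\frac{AXY}{\sqrt{ABXYZ}}=\frac{\tan(|T|/4)}{Z}.$$
It follows that $|T|\ge2\zeta=a+b-c$. ∎

**Proof of Proposition 3.** By Proposition 2, it suffices to show that
$$F_\rho(\lambda_1,\lambda_2,\lambda_3):=\sum_{i=1}^3v(\rho,\lambda_i)\ge0\qquad\text{whenever }\lambda_i\ge0\text{ and }\sum_i\lambda_i=\pi .$$
If some $\lambda_i=0$, the other two sum to $\pi$, so $F_\rho=0$. If $\rho\ge\rho_*$, then $F_\rho=0$ as well. If $\rho\le\pi/4$, then $F_\rho=F_{\pi/4}$. We may therefore assume that $\pi/4\le\rho<\rho_*$ and that all $\lambda_i>0$.

Let $K=(0,\pi)$ if $\rho=\pi/4$, and let $K=[\lambda_-,\lambda_+]\cup[\pi-\lambda_+,\pi-\lambda_-]$ otherwise. For $\lambda\in K$ we have $\ell\le\pi/2$. Moreover, $U=\pi/2-\ell$ if $\lambda\le\pi/2$, and $U=-(\pi/2-\ell)$ if $\lambda>\pi/2$.

*Step 1: all three $\lambda_i$ lie in $K$.* Let $T$ be the triangle with circumradius $\rho$ and these half-angles. By Proposition 2, $F_\rho=\sum_iU(\ell_i,s_i)-\pi/2+|T|$. If all $\lambda_i\le\pi/2$, then
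$$F_\rho=|T|+\pi-\ell_1-\ell_2-\ell_3\ge0$$
by Lemma 5(1). Otherwise exactly one half-angle, say $\lambda_3$, exceeds $\pi/2$. In that case
$$F_\rho=|T|-\ell_1-\ell_2+\ell_3\ge0$$
by Lemma 5(2). This completes the proof for $\rho=\pi/4$.

*Step 2: the general case for $\pi/4<\rho<\rho_*$.* The function $v(\rho,\cdot)$ is continuous and piecewise smooth. By Lemma 3(2) and the odd extension, its derivative is at most $\kappa$. The derivative equals $\kappa$ on the three components of $(0,\pi)\setminus K$, namely
$$(0,\lambda_-),\qquad(\lambda_+,\pi-\lambda_+),\qquad(2\lambda_+,\pi).$$
Suppose that one coordinate lies in one of these intervals. Lower it to the left endpoint of the interval, and add the difference to another coordinate. This move preserves the sum and does not increase $F_\rho$. The lowered coordinate becomes $0$, $\lambda_+$ or $2\lambda_+$. In the first case the new value of $F_\rho$ is zero and we are done. In the other two cases the lowered coordinate lies in $K$.

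If Step 1 does not apply, relabel so that $\lambda_1\notin K$, and lower $\lambda_1$ in favor of $\lambda_2$. We may then assume that $\lambda_1\in\{\lambda_+,2\lambda_+\}$. If Step 1 still does not apply, relabel the other two coordinates so that $\lambda_2\notin K$, and lower $\lambda_2$ in favor of $\lambda_3$. We may then assume that $\lambda_2\in\{\lambda_+,2\lambda_+\}$ as well.

Since $3\lambda_+>\pi$, the only possibility is $\lambda_1=\lambda_2=\lambda_+$ and $\lambda_3=\lambda_-$. Step 1 now applies. ∎

**Proof of Proposition 4.** Fix $\ell$ and let $s$ increase through $(0,\pi/2)$. Then $\lambda<\pi/2$, and $\rho$ increases strictly from $\ell/2$ to $\pi/2$. When $\pi/4<\rho<\rho_*$, relation (4) shows that $\lambda\ge\lambda_+$ if and only if $\ell\ge\pi/2$. Together with (S2), this shows that the pencil passes through the cases of (7) in finitely many intervals. Since $U$ is continuous, it suffices to determine the sign of $dU/ds$ in each case, which we do using (6).

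*Case 1: $\rho<\pi/4$.* Here $\partial_\rho v=0$, and Lemma 3 gives $\partial_\lambda v\le\gamma(\pi/4)\le\gamma(\rho)$. Hence $dU/ds\ge0$.

*Case 2: $\pi/4<\rho<\rho_*$ and $\lambda<\lambda_-$.* By parts (2) and (3) of Lemma 3,
$$\frac{dU}{ds}=-(\kappa-\gamma)\cot\rho\,\sin\lambda+\kappa'\lambda\cos\lambda\le0.$$

*Case 3: $\pi/4<\rho<\rho_*$ and $\lambda_-<\lambda<\lambda_+$.* Here $U=\pi/2-\ell$ is constant.

*Case 4: $\pi/4<\rho<\rho_*$ and $\lambda\ge\lambda_+$.* Here
$$\frac{dU}{ds}=-(\kappa-\gamma)\cot\rho\,\sin\lambda+|\kappa'|\Big(\frac\pi2-\lambda\Big)\cos\lambda .$$
For fixed $\rho$, the right side is nonincreasing in $\lambda$ on $[\lambda_+,\pi/2]$. It vanishes at $\lambda_+$ by Lemma 3(3), so it is nonpositive.

*Case 5: $\rho>\rho_*$.* Here $v=0$ and $\gamma(\rho)<3-2\sqrt3<0$. Hence $dU/ds<0$.

If $\ell<\pi/2$, let $s_0$ be the positive offset at which $\rho=\pi/4$. Then $U$ is nondecreasing on $[0,s_0]$ and nonincreasing afterwards, and $U(\ell,s_0)=U_0+V=\pi/2-\ell$. If $\ell\ge\pi/2$, Case 1 does not occur, so (B) holds with $s_0=0$ and $U(\ell,0)=0$. ∎

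**Proof of Theorem 1.** The cases $N\le2$ are immediate. Let $N\ge3$ and $1\le k\le N-2$, and suppose first that Assumption 1 holds. Applying Proposition 1, then Proposition 3, and then Lemma 1 with Proposition 4, we obtain
$$2\pi\Big\{kN-3\binom{k+1}2\Big\}=\sum_{T\in\mathcal T_{k-1}}\Big(\frac\pi2-|T|\Big)\le\sum_{e\subset\mathcal X}\ \sum_{T\in\mathcal T_{k-1}:\,T\supset e}U\big(\ell_e,s(T,e)\big)\le\sum_{e\subset\mathcal X}2\Big(\frac\pi2-\ell_e\Big)_+ .$$
Each pair of lines contributes four edges, two of length $\theta_{ij}$ and two of length $\pi-\theta_{ij}$. The last sum is therefore $4D$, and
$$D\ge\frac\pi2\Big\{kN-3\binom{k+1}2\Big\}.$$
By continuity, this bound holds without Assumption 1.

Now write $N=3k+r$ with $r\in\{0,1,2\}$, so that $1\le k\le N-2$. Then
$$\frac2\pi S\le\binom N2-kN+3\binom{k+1}2=3k^2+2kr+\binom r2=\Big\lfloor\frac{N^2}3\Big\rfloor .$$
If $r$ of three perpendicular axes carry $k+1$ lines each and the others carry $k$ lines each, then exactly $3k^2+2kr+\binom r2$ pairs are perpendicular. Hence the bound is attained. ∎

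## S4 Proofs for Section 6

**Proof of Corollary 1.** Apply Theorem 1 to $N$ independent copies of the random line and take expectations. This gives $\binom N2\mathbb E[\Theta]\le\pi N^2/6$, and the bound follows as $N\to\infty$. Under the uniform distribution on three perpendicular axes, $\Theta=\pi/2$ with probability $2/3$ and $\Theta=0$ otherwise. ∎

**Proof of Corollary 2.** For $0\le\theta\le\pi/2$, we have $(2\theta/\pi)^\alpha\le2\theta/\pi$ and $\cos^p\theta\ge\cos\theta\ge1-2\theta/\pi$. Both bounds in the corollary therefore follow from Theorem 1.

Each of these two comparisons is strict for $0<\theta<\pi/2$. Equality thus forces any two lines to be equal or perpendicular, so that all the lines lie on three perpendicular axes. If the multiplicities are $n_1,n_2,n_3$, the number of perpendicular pairs is $(N^2-n_1^2-n_2^2-n_3^2)/2$. This equals $\lfloor N^2/3\rfloor$ exactly when the multiplicities differ by at most one. ∎
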